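\documentclass{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\term}[1]{\emph{\textbf{#1}}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\avg}{\langle}{\rangle}

\begin{document}

\title{Slab approximation and uniqueness on the whole phase diagram of percolation with a sublattice of defects}
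\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider bond percolation on $\Z^d$ with parameter $q$ on the edges of $\Z^s\times\{0\}^{d-s}$ and parameter $p$ elsewhere. We show that, for all $(p,q)$ and $1\le s<d$, there is at most one infinite cluster. For $s\ge2$, we show that whenever an infinite cluster exists, one also exists in a two-dimensional slab after both parameters are slightly decreased. Nothing is assumed about $p$, so the bulk may be exactly critical. It follows that the percolation probability is continuous on $[0,1]^2$ and is the uniform limit of its slab versions. The slab theorem comes from a necessary and sufficient condition valid on every connected, locally finite graph with a free action of $\Z^2$, with any number of orbits. The main tool is a new inequality for disconnection probabilities on finite graphs.
\end{abstract}

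{\footnotesize Keywords: Inhomogeneous percolation; Uniqueness; Critical bulk; Grimmett--Marstrand theorem; Correlation inequalities}

\section{Introduction}\label{sec:intro}

In Bernoulli bond percolation on a graph $G=(V,E)$, each edge $e$ is \term{open} with some probability $p_e$ and \term{closed} otherwise, independently of the other edges. The connected components of the open subgraph are the \term{clusters}. We write $A\lr B$ if some cluster meets both $A$ and $B$, and we say that a vertex \term{percolates} if its cluster is infinite.

The model with a sublattice of defects is defined on the hypercubic lattice $\mathbb L^d$. Fix $1\le s<d$, let $H\coloneqq\Z^s\times\{0\}^{d-s}$, and let $\mathsf E_H$ be the set of edges with both endpoints in $H$. Under $P_{p,q}$, the edges of $\mathsf E_H$ have parameter $q$. The other edges, which form the \term{bulk}, have parameter $p$. Let $\theta(p,q)$ be the probability that the origin $o$ percolates, and put
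\[
 q_c(p)\coloneqq\sup\{q:\theta(p,q)=0\},\qquad \sup\varnothing\coloneqq0.
\]
We denote by $\theta_N$ and $q_c^N$ the same quantities for the process restricted to $\mathbb S_N\coloneqq\Z^2\times\{-N,\dots,N\}^{d-2}$, and by $p_c(d)$ the homogeneous critical point.

The phase diagram was studied by Iliev, Janse van Rensburg and Madras~\cite{ijm}, who proved for $s\ge2$ that $q_c$ is strictly decreasing on $[0,p_c(d)]$. The line $p=p_c(d)$ had been considered earlier by Zhang~\cite{zhang} for $d=2$ and by Newman and Wu~\cite{nw} for large $d$. The latter showed that $p_c(d)<q_c(p_c(d))<p_c(s)$ when $d$ is large and $2\le s\le d-3$. Thus this line can carry a phase transition which is different from the homogeneous one.

Our starting point is the work of de Lima, Martineau, Sanna and Valesin~\cite{lmsv}, which has two main theorems. The first gives uniqueness of the infinite cluster if $p\ne p_c(d)$ or $s=d-1$. The second states that, if $s\ge2$, $p<p_c(d)$ and $\delta>0$, then
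\begin{equation}\label{eq:lmsv}
 q_c^N(p+\delta)<q_c(p)+\delta\quad\text{for some }N.
\end{equation}
We remove the restrictions on $p$ from both theorems, and we replace the increase of $p$ in~\eqref{eq:lmsv} by a decrease.

\begin{thm}[Uniqueness of the infinite cluster]\label{thm:unique}
Let $1\le s<d$. For all $p,q\in[0,1]$, there is $P_{p,q}$-almost surely at most one infinite cluster.
\end{thm}

This is the easier of the two results. Its proof combines an argument from~\cite{lmsv} with a version of the relative Burton--Keane theorem of Hutchcroft and Pan~\cite{hp}. Our main result is the following.

\begin{thm}[Approximation on slabs]\label{thm:slabs}
Let $2\le s<d$ and $p,q\in[0,1]$. If $\theta(p,q)>0$, then there exist $N\in\mathbb N$ and $\eps\in(0,1)$ such that
\[
 \theta_N\big((1-\eps)p,(1-\eps)q\big)>0.
\]
\end{thm}

\begin{cor}\label{cor:main}
Let $2\le s<d$.
\begin{enumerate}[label=\textup{\textbf{\roman*.}}]
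\item For every $p\in[0,1]$, we have $q_c^N(p)\to q_c(p)$ as $N\to\infty$.
\item The function $q_c$ is left-continuous on $(0,1]$, and in particular at $p_c(d)$.
\item We have $\theta(p,q_c(p))=0$ for every $p\le p_c(d)$, the endpoint included.
\item The function $\theta$ is continuous on $[0,1]^2$, and $\theta_N\to\theta$ uniformly on $[0,1]^2$.
\end{enumerate}
\end{cor}

On the diagonal $p=q$, Theorem~\ref{thm:slabs} contains two known results. One is the theorem of Grimmett and Marstrand~\cite{gm}. The other is the absence of an infinite cluster at $p_c(d)$. Kozma and Nitzan~\cite{kn} reduced the latter to a gluing inequality, and it was settled in 2026~\cite{leder,openai}; in~\cite{openai} it is proved for all quasi-transitive graphs with $p_c<1$. Wu and Yang~\cite{wy} have since given a different proof on $\Z^d$. We use neither of these two results, nor the gluing inequality.

Let us explain why the critical bulk needs a new argument. The constructions of~\cite{gm,kn} move from one seed to the next by paths which stay in a box comparable to the length of the step. In the present model the seeds have to be placed near $H$. For $p<p_c(d)$ this is arranged in~\cite{lmsv} by means of exponential decay in the bulk. At $p=p_c(d)$ there is no such decay, and two nearby seeds might be joined only through excursions on a much larger scale. The results for quasi-transitive graphs do not apply either, because the symmetry group of $P_{p,q}$ has infinitely many orbits when $p\ne q$.

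Our proof never needs to confine a path to a box comparable to the distance between its endpoints, and so it works in a general setting. A \term{periodic model of rank} $k\ge1$ consists of:
\begin{itemize}
\item a connected, locally finite graph $G=(V,E)$;
\item an action $v\mapsto x+v$ of $\Z^k$ by automorphisms of $G$, which is free on $V$;
\item parameters $p_e\in(0,1]$ which are invariant under the action.
\end{itemize}
A \term{slab} is a set $\Z^k+K$ with $K\subset V$ finite. A cluster is \term{wide} if it has infinitely many vertices in some slab, or equivalently in some orbit.

\begin{thm}[Periodic graphs]\label{thm:general}
For a periodic model of rank $2$ with $p_e<1$ for every $e$, the following are equivalent.
\begin{enumerate}[label=\textup{\textbf{\alph*.}}]
\item With positive probability there is a wide cluster.
\item For some slab $\Sigma$ and some $\eps\in(0,1)$, percolation with parameters $(1-\eps)p_e$ on the subgraph induced by $\Sigma$ has an infinite cluster almost surely.
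\end{enumerate}
\end{thm}

No reflection symmetry, bound on degrees or decay of connectivities is assumed. The key ingredient is Theorem~\ref{thm:cut}, which compares the cost of a random cut of a set of terminals with the costs of isolating the terminals one at a time. It rests on the inequality of van den Berg, H\"aggstr\"om and Kahn~\cite{bhk}, through a lemma of~\cite{kn}. We use it to show that there are few cheap ways to separate well-connected seeds, by analogy with Karger's bound on the number of near-minimum cuts of a graph~\cite{ks}. This allows a large deviation estimate to pass from one scale to the next. The closest argument in spirit is that of~\cite{wy}, which also combines an inequality proved by induction on edges with a triangle inequality across scales. The inequality and the quantity iterated there are different from ours.

Section~\ref{sec:unique} treats uniqueness. Section~\ref{sec:slabs} contains the cut inequality, the proof of Theorem~\ref{thm:general}, and its application to the sublattice of defects. Throughout, we use the Harris and BK inequalities as stated in~\cite[Chapter~2]{grimmett}, and we write $\norm{\cdot}$ for the supremum norm.

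\section{Uniqueness of the infinite cluster}\label{sec:unique}

\subsection{General background}

In a periodic model, every finite set of vertices is disjoint from all but finitely many of its translates. The percolation measure $P$ is therefore mixing, and hence ergodic, under the action. For Cayley graphs, the uniqueness assertion below is a case of the relative Burton--Keane theorem of~\cite{hp}. We give a direct proof in our setting, modelled on~\cite{ns,bk}.

\begin{prop}\label{prop:wide}
In a periodic model of rank $k\ge1$, either there is almost surely no wide cluster, or there is almost surely exactly one. In the second case it almost surely has infinitely many vertices in every orbit.
\end{prop}

\begin{proof}
By ergodicity, the number of wide clusters is almost surely constant. Opening finitely many edges merges finitely many clusters, and a finite union of clusters which are not wide is not wide. If the constant were finite and at least $2$, opening a path between two wide clusters would lower it with positive probability. So it is $0$, $1$ or $\infty$. Suppose that it is $\infty$.

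Choose a finite connected set $S$ such that, with positive probability, $S$ meets three distinct clusters which each have infinitely many vertices in $\Sigma\coloneqq\Z^k+S$. Let $\mathcal F$ be the event that all edges inside $S$ are open and that deleting $S$ from its cluster leaves at least three components with infinitely many vertices in $\Sigma$. By local finiteness and independence, $t\coloneqq P(\mathcal F)/2>0$. Let $\Delta$ be the number of edges leaving $S$, and fix $n$ such that the sets $nx+S$, $x\in\Z^k$, are pairwise disjoint.

Write $B_\rho\coloneqq\{-\rho,\dots,\rho\}^k$ and let $m\ge1$. Choose $\rho$ so large that the following event has probability at least $t$: the event $\mathcal F$ occurs, and three of the components in its definition each have at least $\Delta m$ vertices in $B_\rho+S$. Given $\ell\ge1$, let $X$ be the set of $x\in B_\ell$ for which the translate of this event by $nx$ occurs, and let $Y\coloneqq B_{n\ell+\rho}+S$. We claim that
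\begin{equation}\label{eq:forks}
 m\abs X\le\abs Y.
\end{equation}

Contract each set $nx+S$, $x\in X$, to a single vertex. In each cluster meeting $Y$, choose a finite rooted open tree which contains the images of all its points of $Y$. Call a vertex of such a tree \emph{large} if at least $m$ points of $Y$ are mapped to it or to its descendants. Deleting the vertex corresponding to $x\in X$ splits its tree into at most $\Delta$ subtrees. Each of them lies in one component of the cluster with $nx+S$ deleted. Hence at least three of the subtrees carry $m$ or more points of $Y$, and the vertex has at least two large children. The large vertices thus form a rooted forest with at least $\abs X$ leaves. Distinct leaves have disjoint sets of descendants, which proves~\eqref{eq:forks}.

Taking expectations gives $mt(2\ell+1)^k\le\abs S(2n\ell+2\rho+1)^k$. Letting $\ell\to\infty$, we obtain $mt\le\abs Sn^k$ for every $m$, which is impossible.

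Finally, suppose that there is exactly one wide cluster. Since $G$ is connected, every vertex belongs to it with positive probability. The last assertion then follows from the ergodic theorem.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unique}}

If $p=1$, the open subgraph is connected. If $p=0$, the statement is uniqueness for homogeneous percolation on $\Z^s$~\cite{akn,bk}. Let $0<p<1$. The lattice $\mathbb L^d$, with $\mathsf E_H$ deleted if $q=0$, is a periodic model of rank $s$. By Proposition~\ref{prop:wide}, it suffices to show that almost surely every infinite cluster has infinitely many vertices in $H$. The argument is adapted from~\cite[Section~3.3]{lmsv}.

Suppose that, with positive probability, some infinite cluster has finitely many vertices in $H$. Deleting these vertices leaves an infinite cluster of the configuration on $\Z^d\setminus H$, joined to $H$ by finitely many open edges. These edges have parameter $p<1$, and there are countably many finite sets of edges. By closing them, we see that with positive probability some infinite cluster is disjoint from $H$.

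This last event does not depend on the edges of $\mathsf E_H$, so it also has positive probability under $P_{p,p}$. In particular $\theta(p,p)>0$. By ergodicity under translations along $H$, some vertex of $H$ percolates $P_{p,p}$-almost surely. Thus there are two infinite clusters with positive $P_{p,p}$-probability, contrary to~\cite{akn,bk}.\qed

\section{Approximation on slabs}\label{sec:slabs}

\subsection{A cut inequality}\label{sec:cut}

In this subsection $G$ is a finite graph, possibly with multiple edges, and $p_e\in[0,1)$ for every edge. Fix a set $T$ of vertices, called \term{terminals}. The \term{cost} of a set $A\subset T$ is
\[
 D(A)\coloneqq-\log P(A\nlr T\setminus A)\in[0,\infty).
\]
Thus $D(A)=D(T\setminus A)$ and $D(\varnothing)=0$. We shall evaluate this deterministic function at a random set $\mathsf A$. Probability and expectation for the law of $\mathsf A$ are denoted by $\Pr$ and $\avg\cdot$.

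\begin{thm}[Cut inequality]\label{thm:cut}
Let $\sigma>0$, and let $\mathsf A$ be a random subset of $T$ such that $\Pr(\abs{\mathsf A\cap\{v,v'\}}=1)\ge\sigma$ for all distinct $v,v'\in T$. Then
\begin{equation}\label{eq:cut}
 \sum_{v\in T}D(\{v\})\le\frac6\sigma\,\avg{D(\mathsf A)}.
\end{equation}
\end{thm}

For a set $X$ of vertices, let $C_X$ be the set of open edges in the clusters that meet $X$. Van den Berg, H\"aggstr\"om and Kahn~\cite[Theorem~1.5]{bhk} proved the following; the version for sets is obtained from the version for two vertices by identifying vertices.
\begin{quote}
Let $X$ and $X'$ be disjoint sets of vertices. Conditionally on $X\nlr X'$, any two functions of $(C_X,C_{X'})$ which are increasing in $C_X$ and decreasing in $C_{X'}$ have nonnegative covariance.
\end{quote}
We need only the following consequence, which is Lemma~2 of Kozma and Nitzan~\cite{kn}. We recall their proof.

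\begin{lem}\label{lem:super}
Let $w\notin T$, and put $\phi(B)\coloneqq P(w\lr B\mid B\nlr T\setminus B)$ for $B\subset T$. If $B,B'\subset T$ are disjoint and $B\cup B'\ne T$, then $\phi(B)+\phi(B')\le\phi(B\cup B')$.
\end{lem}

\begin{proof}
We may assume that $B$ and $B'$ are nonempty. Let $B''\coloneqq T\setminus(B\cup B')$, and let $\mathcal S$ be the event that no cluster meets two of $B,B',B''$. The event $\{w\lr B\}$ is increasing in $C_B$, while $\{B'\nlr B''\}$ is decreasing in $C_{B'\cup B''}$. Hence $\phi(B)\le P(w\lr B\mid\mathcal S)$, and likewise for $B'$. On $\mathcal S$, the events $\{w\lr B\}$ and $\{w\lr B'\}$ are disjoint, so
\[
 \phi(B)+\phi(B')\le P(w\lr B\cup B'\mid\mathcal S).
\]
The event $\{w\lr B\cup B'\}$ is increasing in $C_{B\cup B'}$, and $\{B\nlr B'\}$ is decreasing in $C_{B\cup B'}$. Given $B\cup B'\nlr B''$, their covariance is therefore nonpositive. So the right-hand side is at most $\phi(B\cup B')$.
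\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Put $\kappa\coloneqq6/\sigma$ and
\[
 \Phi\coloneqq\sum_{v\in T}D(\{v\})-\kappa\avg{D(\mathsf A)}.
\]
We keep $T$ and the law of $\mathsf A$ fixed, and prove that $\Phi\le0$ by induction on the number of edges. Loops play no role and are discarded. If no edge touches a terminal, then $\Phi=0$.

Suppose that an edge $e$ joins two terminals, and let $c\coloneqq-\log(1-p_e)$. Deleting $e$ lowers $D(A)$ by $c$ if $A$ contains exactly one endpoint of $e$, and leaves $D(A)$ unchanged otherwise. The contribution of $e$ to $\Phi$ is thus at most $2c-\kappa\sigma c\le0$, and the induction hypothesis applies.

In the remaining case, there is an edge $e=\{v,w\}$ with $v\in T$ and $w\notin T$. Replace its parameter by $t\in[0,1]$, and write $D_t$ and $\Phi(t)$ for the resulting quantities. The values $t=0$ and $t=1$ correspond to deleting and contracting $e$. By induction, $\Phi(0)\le0$ and $\Phi(1)\le0$. We shall prove that
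\begin{equation}\label{eq:quasi}
 \Phi'(t)>0\quad\Longrightarrow\quad\Phi''(t)>0.
\end{equation}
This implies that once $\Phi'$ is positive it stays positive. So the maximum of $\Phi$ over $[0,1]$ is attained at an endpoint, which completes the induction.

Let $T'\coloneqq T\setminus\{v\}$, and define $\phi$ as in Lemma~\ref{lem:super}, in the graph with $e$ deleted. Let $B\subset T'$. If $B\nlr T\setminus B$ in that graph, then opening $e$ destroys this event precisely when $w\lr B$. Also $\phi(B)<1$, since all edges are closed with positive probability. Hence $D_t(B)=D_0(B)-\log(1-t\phi(B))$, and
\[
 \frac{d}{dt}D_t(B)=\psi(B)\coloneqq\frac{\phi(B)}{1-t\phi(B)},\qquad
 \frac{d^2}{dt^2}D_t(B)=\psi(B)^2.
\]
By Lemma~\ref{lem:super}, $\phi$ is superadditive, and in particular increasing, on subsets of $T'$. For disjoint $B,B'\subset T'$ we get
\begin{equation}\label{eq:psi}
 \psi(B\cup B')\ge\frac{\phi(B)+\phi(B')}{1-t\phi(B\cup B')}\ge\psi(B)+\psi(B').
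\end{equation}

Let $\mathsf B$ be whichever of $\mathsf A$ and $T\setminus\mathsf A$ does not contain $v$. Then $\Pr(z\in\mathsf B)\ge\sigma$ for every $z\in T'$. Put
\[
 \alpha\coloneqq\psi(T'),\qquad\beta\coloneqq\sum_{z\in T'}\psi(\{z\}),\qquad\xi\coloneqq\psi(\mathsf B).
\]
By~\eqref{eq:psi}, we have $\beta\le\alpha$ and $\sum_{z\in\mathsf B}\psi(\{z\})\le\xi\le\alpha$. Since $D_t(\{v\})=D_t(T')$,
\[
 \Phi'(t)=\alpha+\beta-\kappa\avg\xi,\qquad\Phi''(t)\ge\alpha^2-\kappa\avg{\xi^2}.
\]

Assume that $\Phi'(t)>0$. Then $\alpha>0$ and $\kappa\avg\xi<2\alpha$. Markov's inequality gives $\Pr(\xi>\alpha/2)\le4/\kappa=2\sigma/3$. Consequently,
\[
 \avg{\xi(\alpha-\xi)}\ge\frac\alpha2\sum_{z\in T'}\psi(\{z\})\Pr(z\in\mathsf B,\ \xi\le\alpha/2)
 \ge\frac\alpha2\cdot\beta\cdot\frac\sigma3=\frac{\alpha\beta}\kappa.
\]
It follows that
\[
 \Phi''(t)\ge\alpha^2-\kappa\alpha\avg\xi+\kappa\avg{\xi(\alpha-\xi)}
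 \ge\alpha\big(\alpha+\beta-\kappa\avg\xi\big)=\alpha\Phi'(t)>0,
\]
which is~\eqref{eq:quasi}.
\end{proof}

\begin{rem}\label{rem:infinite}
Inequality~\eqref{eq:cut} remains true on a countable, locally finite graph, with finitely many disjoint finite sets as terminals. Indeed, contracting each set to a vertex does not alter the events $\{A\nlr T\setminus A\}$, and the costs converge along an exhaustion by finite subgraphs.
\end{rem}

\begin{rem}
The inequality is special to bond percolation. Suppose that the terminals are joined only through one common site, which is open with probability $1/2$. Then every nontrivial cut has cost $\log2$, and~\eqref{eq:cut} fails for uniform $\mathsf A$ and large $\abs T$.
\end{rem}

\subsection{Technical lemmas}\label{sec:technical}

In Theorem~\ref{thm:general}, statement \textbf{b} implies statement \textbf{a} by monotonicity. In this subsection and the next, we assume \textbf{a}. By Proposition~\ref{prop:wide}, there is almost surely a unique wide cluster $\mathcal W$. We first make four choices, in the order given. Set
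\[
 \eta\coloneqq\exp(-10^5).
\]

\medskip\noindent\textbf{The seed.} Choose a finite set $S\subset V$ with $P(S\cap\mathcal W=\varnothing)\le\eta/4$. Any two translates of $S$ are then connected with probability at least $1-\eta/2$. Let $\gamma$ be the probability that all edges touching $S$ are closed, and note that $0<\gamma\le\eta$. Put $\zeta\coloneqq(\gamma/2)^3$.

\medskip\noindent\textbf{The core.} Fix an orbit $O$, and let $U\supset S$ be finite. Among the clusters of the configuration restricted to $U$ which meet $S$, select one with the most vertices in $O$, breaking ties by a fixed rule. Its intersection $M$ with $S$ is the \term{core}. The core depends only on the edges inside $U$, and it lies in one cluster.

Let $U$ increase to $V$. Almost surely on $\{S\cap\mathcal W\ne\varnothing\}$, we eventually have $M=S\cap\mathcal W$, because $\mathcal W$ has infinitely many vertices in $O$ and every other cluster has finitely many. We may therefore fix $U$ so that
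\[
 P\big((S\setminus M)\cap\mathcal W\ne\varnothing\big)<\zeta.
\]
Every cluster other than $\mathcal W$ meets the slab $\Z^2+U$ in a finite set. Hence we may fix $n$ so large that the sets $U_x\coloneqq nx+U$, $x\in\Z^2$, are pairwise disjoint and
\begin{equation}\label{eq:irr0}
 P\Big(S\setminus M\lr\bigcup_{y\ne0}U_y\Big)<\zeta.
\end{equation}
We call the elements of $\Z^2$ \term{sites}. Put $S_x\coloneqq nx+S$, define its core $M_x$ by translating the rule above, and write $S_A\coloneqq\bigcup_{x\in A}S_x$. A site $x$ is \term{irregular} if $S_x\setminus M_x\lr\bigcup_{y\ne x}U_y$, and \term{regular} otherwise.

\medskip\noindent\textbf{The scales.} Choose a finite set $W\subset V$ such that $P(S_0\lr S_u\text{ inside }W)>1-\eta$ whenever $\norm u=1$. Choose $r\ge1$ such that the sets $nx+W$, $x\in r\Z^2$, are pairwise disjoint. Put $J\coloneqq r^2+2$, and fix integers $j$ and $R$ with
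\begin{equation}\label{eq:scales}
 2^j\ge10^4J,\qquad R=20^j.
\end{equation}

\medskip\noindent\textbf{The slab.} Given a slab $\Sigma\supset U\cup W$ and $\eps\in(0,1)$, let $\PP$ be the product measure with parameters $(1-\eps)p_e$ on the edges inside $\Sigma$ and $0$ elsewhere. It is invariant under $\Z^2$. We fix $\Sigma$ large enough and $\eps$ small enough that
\begin{align}
 \PP(S_0\lr S_u\text{ inside }W)&\ge1-\eta&&\text{for }\norm u=1,\label{eq:near}\\
 \PP(S_0\lr S_u)&\ge1-\eta&&\text{for }\norm u\le R,\label{eq:far}\\
 \PP(0\text{ is irregular})&\le\zeta.\label{eq:irr}
\end{align}
Conditions~\eqref{eq:near} and~\eqref{eq:far} can be met because they involve finitely many connection events, each witnessed by a finite path, and the inequalities are strict under $P$. For~\eqref{eq:irr}, couple $\omega'\sim\PP$ and $\omega\sim P$ monotonically, so that $\omega'\le\omega$. The two configurations agree inside $U$ with probability tending to $1$ as $\eps\to0$. When they do, their cores agree, and irregularity of $0$ in $\omega'$ implies irregularity of $0$ in $\omega$. So~\eqref{eq:irr} follows from~\eqref{eq:irr0}.

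\medskip
Our goal is to show that there is $\PP$-almost surely an infinite cluster. We begin by showing that irregular sites are sparse, although irregularity is not a local event.

\begin{lem}\label{lem:irregular}
For every finite $X\subset\Z^2$, we have $\PP(\text{all sites of $X$ are irregular})\le\gamma^{\abs X}$.
\end{lem}

\begin{proof}
Condition on the edges inside the sets $U_y$, $y\in\Z^2$. This determines the cores. An open path from $S_x\setminus M_x$, stopped when it first reaches $\bigcup_{y\ne x}U_y$, uses no edge inside any $U_y$ with $y\ne x$. Thus irregularity of $x$ becomes an increasing event of the remaining edges, and its conditional probability $g_x$ depends only on the configuration inside $U_x$. The variables $g_x$ are independent, and have mean at most $\zeta$ by~\eqref{eq:irr}.

We claim that if all sites of $X$ are irregular, then at least $\abs X/3$ of these events have edge-disjoint witnesses. Choose a witnessing path for each $x\in X$, starting at some $v_x\in S_x\setminus M_x$. Consider a connected component of the union of these paths, and suppose that it contains $m$ of the vertices $v_x$. If $m=1$, keep the corresponding path.

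If $m\ge2$, we use a standard pairing argument. Choose $\lfloor m/2\rfloor\ge m/3$ disjoint pairs of these vertices, and a path in the component joining each pair, so that the total length is minimal. These paths are edge-disjoint: if two of them shared an edge, deleting it from both and pairing the four endpoints differently would reduce the total length. A path from $v_x$ to $v_{x'}$, stopped as above, witnesses that $x$ is irregular. This proves the claim.

By the BK inequality, the conditional probability that all sites of $X$ are irregular is at most the sum of $\prod_{x\in X'}g_x$ over the sets $X'\subset X$ with $\abs{X'}\ge\abs X/3$. The expectation of this sum is at most $2^{\abs X}\zeta^{\abs X/3}=\gamma^{\abs X}$.
\end{proof}

For sites $x$ and $y$, write
\[
 x\equiv y\quad\text{if $x=y$, or if $x$ and $y$ are both regular and $S_x\lr S_y$}.
\]
If $y$ is regular, every cluster which meets both $S_y$ and another seed contains $M_y$. Hence $\equiv$ is an equivalence relation, and the cores of the sites in one class lie in a single cluster. It therefore suffices to find an infinite class. The next lemma relates $\equiv$ to the costs of Section~\ref{sec:cut}.

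\begin{lem}\label{lem:compare}
Let $T\subset\Z^2$ be finite and $A\subset T$. Put $D(A)\coloneqq-\log\PP(S_A\nlr S_{T\setminus A})$. Then
\[
 \PP(x\not\equiv y\text{ for all }x\in A,\ y\in T\setminus A)\le2^{\abs T}e^{-D(A)/2}.
\]
\end{lem}

\begin{proof}
For $X\subset T$, let $a_X$ be the probability that the event in the statement occurs and that $X$ is the set of irregular sites of $T$. Lemma~\ref{lem:irregular} gives $a_X\le\gamma^{\abs X}$. Moreover, $a_X\le\PP(\mathcal D)$, where $\mathcal D\coloneqq\{S_{A\setminus X}\nlr S_{T\setminus(A\cup X)}\}$.

If $\mathcal D$ occurs and all edges touching $S_X$ are closed, then $S_A\nlr S_{T\setminus A}$. By the Harris inequality, $\gamma^{\abs X}\PP(\mathcal D)\le e^{-D(A)}$. Multiplying the two bounds on $a_X$ gives $a_X^2\le e^{-D(A)}$. Now sum over $X$.
\end{proof}

For a finite set $F\subset\Z^2$, let $\nu(F)$ be the largest size of a subset of $F$ whose points are at mutual distances greater than $R$. The function $\nu$ is increasing, subadditive and translation invariant. Also, $\nu(F)\ge1$ if $F\ne\varnothing$.

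The next lemma is our only use of the cut inequality. It says that, after conditioning on an event of probability $e^{-h}$, the relation $\equiv$ on $F$ is approximately determined by its restriction to a deterministic set of at most $h+2\nu(F)$ sites.

\begin{lem}[Few representatives]\label{lem:net}
Let $\mathcal E$ be an event with $\PP(\mathcal E)=e^{-h}>0$, let $\mu\coloneqq\PP(\,\cdot\mid\mathcal E)$, and let $F\subset\Z^2$ be finite and nonempty. There exist a deterministic set $T\subset F$ and a deterministic map $c\colon F\to T$ such that
\[
 \abs T\le h+2\nu(F)\qquad\text{and}\qquad\mu\big(x\not\equiv c(x)\big)\le\frac1{800}\quad\text{for all }x\in F.
\]
\end{lem}

\begin{proof}
Let $T$ be a maximal subset of $F$ such that $\mu(x\not\equiv y)>1/800$ for all distinct $x,y\in T$. Maximality provides the map $c$. It remains to bound $\abs T$.

Sample a configuration from $\mu$, and keep each class of $\equiv$ independently with probability $1/2$. Let $\mathsf A$ be the set of sites of $T$ whose class is kept. The law of $\mathsf A$ satisfies the hypothesis of Theorem~\ref{thm:cut} with $\sigma=1/1600$. Since $\mu\le e^h\PP$, Lemma~\ref{lem:compare} gives
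\[
 \Pr(\mathsf A=A)\le e^h\,2^{\abs T}e^{-D(A)/2}\qquad\text{for every }A\subset T.
\]
Hence $\avg{e^{D(\mathsf A)/2}}\le e^h4^{\abs T}$, and Jensen's inequality yields $\avg{D(\mathsf A)}\le2h+3\abs T$.

All but at most $\nu(F)$ sites $x\in T$ are within distance $R$ of another site of $T$. For such $x$, condition~\eqref{eq:far} gives $D(\{x\})\ge-\log\eta=10^5$. By Theorem~\ref{thm:cut} and Remark~\ref{rem:infinite},
\[
 10^5\big(\abs T-\nu(F)\big)\le9600\,\big(2h+3\abs T\big).
\]
In particular $\abs T-\nu(F)\le h/2+\abs T/2$, which is the required bound.
\end{proof}

\subsection{The renormalization process}\label{sec:renorm}

In this subsection $F$ always denotes a finite nonempty set of sites. For $u\in\Z^2$, let
\[
 Y_u(F)\coloneqq\abs{\{x\in F:x\not\equiv x+u\}}.
\]
We prove large deviation bounds for $Y_u(F)$ by induction on the length of $u$. At each step the length is multiplied by $20$ and the rate per site is divided by $200$. Since $20^2>200$, the rate for a square of side $\norm u$ grows. This is where rank $2$ is needed.

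\begin{lem}[Initial scale]\label{lem:base}
If $\norm u\le1$, then $\PP(Y_u(F)\ge\abs F/2)\le\exp(-\abs F/J)$ for every $F$.
\end{lem}

\begin{proof}
We may assume that $u\ne0$. If $x\not\equiv x+u$, then $x$ is irregular, or $x+u$ is irregular, or $S_x$ and $S_{x+u}$ are not connected inside $nx+W$. As $x$ ranges over $F$, this gives $3\abs F$ events. Divide them into $J=r^2+2$ families: one for each of the first two types, and one for each residue class of $x$ modulo $r\Z^2$ for the third type.

Within one family, any $m$ events occur together with probability at most $\eta^m$. This follows from Lemma~\ref{lem:irregular} for the first two types, and from~\eqref{eq:near} and independence for the third. So if $Z$ counts the events that occur in a family of size $\ell$, expanding the product gives $\mathbf E\,e^{4Z}\le(1+e^4\eta)^\ell$, where $\mathbf E$ is expectation under $\PP$. By H\"older's inequality,
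\[
 \mathbf E\exp\big(4Y_u(F)/J\big)\le(1+e^4\eta)^{3\abs F/J}\le\exp(\abs F/J).
\]
Markov's inequality completes the proof.
\end{proof}

The main step lowers the proportion $1/2$ to $1/40$. A union bound over all subsets of $F$ would be too expensive for this, because the rate is small. Lemma~\ref{lem:net} lets us sum over subsets of the representatives instead.

\begin{lem}[Lowering the threshold]\label{lem:dilute}
Let $u\in\Z^2$ and $\lambda>0$. Suppose that
\begin{equation}\label{eq:half}
 \PP\big(Y_u(F)\ge\abs F/2\big)\le\exp\big(-\lambda\abs F+11\nu(F)\big)\quad\text{for every }F.
\end{equation}
Then
\begin{equation}\label{eq:fortieth}
 \PP\big(Y_u(F)\ge\abs F/40\big)\le\exp\big(-\lambda\abs F/200+8\nu(F)\big)\quad\text{for every }F.
\end{equation}
\end{lem}

\begin{proof}
Fix $F$ and let $\mathcal E\coloneqq\{Y_u(F)\ge\abs F/40\}$. We may assume that $\PP(\mathcal E)=e^{-h}>0$. Apply Lemma~\ref{lem:net} to $\mathcal E$ and the set $F\cup(F+u)$. This gives $\mu$, $T$ and $c$, with $\abs T\le h+4\nu(F)$. The random set
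\[
 X\coloneqq\{x\in F:x\not\equiv c(x)\text{ or }x+u\not\equiv c(x+u)\}
\]
has mean size at most $\abs F/400$ under $\mu$. By Markov's inequality, the event $\mathcal E'\coloneqq\mathcal E\cap\{\abs X\le\abs F/200\}$ satisfies $\PP(\mathcal E')\ge e^{-h}/2$.

For $A\subset T$, define the deterministic set
\[
 F_A\coloneqq\{x\in F:\text{exactly one of $c(x)$ and $c(x+u)$ lies in }A\}.
\]
Consider a configuration in $\mathcal E'$. At least $\abs F/40-\abs F/200=\abs F/50$ sites $x\in F$ satisfy $c(x)\not\equiv c(x+u)$. A uniformly chosen union $A$ of classes of $\equiv$ restricted to $T$ places each such $x$ in $F_A$ with probability $1/2$. So some union of classes $A$ has $\abs{F_A}\ge\abs F/100$. For this $A$, every $x\in F_A\setminus X$ satisfies
\[
 x\equiv c(x)\not\equiv c(x+u)\equiv x+u.
\]
Since $\abs X\le\abs F/200\le\abs{F_A}/2$, we obtain $Y_u(F_A)\ge\abs{F_A}/2$.

We now sum~\eqref{eq:half} over the sets $F_A$ of size at least $\abs F/100$, and find
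\[
 \tfrac12e^{-h}\le2^{\abs T}\exp\big(-\lambda\abs F/100+11\nu(F)\big).
\]
As $\abs T+1\le h+5\nu(F)$, taking logarithms gives $-h\le h-\lambda\abs F/100+16\nu(F)$. This is~\eqref{eq:fortieth}.
\end{proof}

\begin{prop}\label{prop:scales}
For every $i\ge0$ and every $u$ with $\norm u\le20^i$, the bounds~\eqref{eq:half} and~\eqref{eq:fortieth} hold with $\lambda=\lambda_i\coloneqq200^{-i}/J$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:dilute}, it is enough to prove~\eqref{eq:half}. For $i=0$ it follows from Lemma~\ref{lem:base}. Assume the proposition for $i$, and let $\norm u\le20^{i+1}$. Write $u=u_1+\dots+u_{20}$ with $u_m\in\Z^2$ and $\norm{u_m}\le20^i$. Since $\equiv$ is transitive,
\[
 Y_u(F)\le\sum_{m=1}^{20}Y_{u_m}(F+u_1+\dots+u_{m-1}).
\]
If the left-hand side is at least $\abs F/2$, then some term on the right is at least $\abs F/40$. By~\eqref{eq:fortieth} at level $i$, and because $20<e^3$,
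\[
 \PP\big(Y_u(F)\ge\abs F/2\big)\le20\exp\big(-\lambda_{i+1}\abs F+8\nu(F)\big)
 \le\exp\big(-\lambda_{i+1}\abs F+11\nu(F)\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We finish with a Peierls argument. Let $b\coloneqq R/2$, and partition the sites into the \term{blocks} $Q_z\coloneqq bz+\{0,\dots,b-1\}^2$, $z\in\Z^2$. By~\eqref{eq:scales},
\[
 \frac{\lambda_jb^2}{200}=\frac{2^j}{800J}\ge12.
\]
If $F$ is a union of $m$ blocks, then $\abs F=mb^2$ and $\nu(F)\le m$. Proposition~\ref{prop:scales} with $i=j$ therefore gives
\begin{equation}\label{eq:blocks}
 \PP\big(Y_u(F)\ge\abs F/40\big)\le e^{-4m}\qquad\text{for }\norm u\le2b.
\end{equation}

Call an edge $\{z,z'\}$ of the square lattice \term{good} if one class of $\equiv$ contains more than three quarters of $Q_z\cup Q_{z'}$, and \term{bad} otherwise. The class of a good edge contains more than half of each of the two blocks. Hence two good edges with a common endpoint have the same class, and an infinite path of good edges produces an infinite class.

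Let $\Gamma$ be a finite nonempty set of edges of the square lattice, and let $F$ be the union of the blocks indexed by their endpoints. The number of these blocks is $m\ge\abs\Gamma/2$. Suppose that every edge of $\Gamma$ is bad. Then each $x\in F$ is inequivalent to at least $b^2/2$ sites at distance less than $2b$, so
\[
 \sum_{\norm u<2b}Y_u(F)\ge\frac{b^2}2\abs F.
\]
The sum has fewer than $16b^2$ terms, so one of them is at least $\abs F/32$. By~\eqref{eq:blocks},
\[
 \PP(\text{every edge of $\Gamma$ is bad})\le16b^2e^{-2\abs\Gamma}.
\]

There are at most $\ell\,3^\ell$ dual circuits of length $\ell$ around the origin, and $3<e^2$. By the Borel--Cantelli lemma, almost surely only finitely many such circuits cross bad edges exclusively. If all components of good edges were finite, every box would be surrounded by a circuit of this kind. So there is almost surely an infinite path of good edges, hence an infinite class, hence an infinite cluster. Under $\PP$, this cluster lies in $\Sigma$.
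\end{proof}

\begin{example}
Let $G$ be a Cayley graph of a finitely generated group with a subgroup $\Lambda\cong\Z^2$. Let $p_c(\Lambda;G)\in(0,1)$ be the threshold for the existence of a cluster with infinitely many vertices in $\Lambda$. By Proposition~\ref{prop:wide}, such a cluster exists exactly when a wide cluster does. Theorem~\ref{thm:general} shows that there is none at $p_c(\Lambda;G)$. In the terminology of Hutchcroft and Pan, $\Z^2$ is an \emph{obstacle to uniqueness}, which is one case of a conjecture in~\cite{hp}.
\end{example}

\subsection{Proofs of Theorem~\ref{thm:slabs} and Corollary~\ref{cor:main}}\label{sec:defects}

\begin{proof}[Proof of Theorem~\ref{thm:slabs}]
Suppose first that $p=1$ or $q=1$. Then $\mathbb S_1$ contains a copy of the square lattice whose edges all have parameter $1$, and which either contains $o$ or is joined to $o$ by an edge of parameter $1$. The conclusion follows from $p_c(2)<1$.

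Now let $p,q<1$. Let $G$ be the component of $o$ in the graph formed by the edges with positive parameter. Its vertex set is $\Z^d$ if $p>0$. If $p=0$, then $q>0$ and its vertex set is $H$. With the translations by $\Z^2\times\{0\}^{d-2}$, it is a periodic model of rank $2$.

Since $\theta(p,q)>0$, the ergodic theorem shows that almost surely infinitely many vertices in the orbit of $o$ percolate. By Theorem~\ref{thm:unique} they lie in one cluster, which is therefore wide. Theorem~\ref{thm:general} provides $\eps$, a slab $\Sigma$, and a vertex $v$ which percolates inside $\Sigma$ with positive probability under $P_{(1-\eps)p,(1-\eps)q}$. Choose $N$ so that $\mathbb S_N$ contains $\Sigma$ and a path of $G$ from $o$ to $v$, and apply the Harris inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Note that $q_c\le q_c^N\le p_c(2)<1$, that these functions are nonincreasing in $p$, and that $q_c^N$ is nonincreasing in $N$. If $q_c(p)<q\le1$, Theorem~\ref{thm:slabs} gives $N$ and $\eps$ with $q_c^N((1-\eps)p)\le q$. Letting $q$ decrease to $q_c(p)$ proves \textbf{i} and \textbf{ii}.

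Theorem~\ref{thm:slabs} on the diagonal shows that $\theta(p_c(d),p_c(d))=0$. Hence $q_c(p)\ge p_c(d)>0$ for $p\le p_c(d)$. If $\theta(p,q_c(p))$ were positive for such a $p$, the theorem would give $\theta(p,(1-\eps)q_c(p))>0$, contradicting the definition of $q_c(p)$. This proves \textbf{iii}.

For \textbf{iv}, we first show that, for every $(p,q)$,
\begin{equation}\label{eq:limit}
 \sup_{N,\,\eps}\ \theta_N\big((1-\eps)p,(1-\eps)q\big)=\theta(p,q).
\end{equation}
We follow the argument of van den Berg and Keane~\cite{bkeane}, and may assume that $\theta(p,q)>0$. Couple all parameters by independent uniform labels, declaring an edge open when its label is strictly smaller than its parameter. By Theorem~\ref{thm:slabs} and Kolmogorov's zero--one law, for some $N_0$ and $\eps_0$ there is almost surely an infinite cluster $\mathcal C$ in $\mathbb S_{N_0}$ at parameters $(1-\eps_0)(p,q)$. If $o$ percolates at $(p,q)$, then by Theorem~\ref{thm:unique} it is joined to $\mathcal C$ by a finite path which is open at $(p,q)$. For all large $N$ and small $\eps$, this path lies in $\mathbb S_N$ and is open at $(1-\eps)(p,q)$. Monotone convergence gives~\eqref{eq:limit}.

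The function $\theta$ is a decreasing limit of polynomials, so it is upper semicontinuous. Together with~\eqref{eq:limit} and monotonicity, this shows the following. For each $(p,q)$ and $\delta>0$, there are an integer $N$ and a neighbourhood of $(p,q)$ in $[0,1]^2$ on which
\[
 \theta(p,q)-\delta\le\theta_N\le\theta\le\theta(p,q)+\delta.
\]
So $\theta$ is continuous. Since $\theta_N$ increases with $N$, compactness of $[0,1]^2$ gives uniform convergence.
\end{proof}

\begin{rem}
Theorem~\ref{thm:general} is false in rank $1$, as is seen by letting $\Z$ act on the supercritical square lattice. Accordingly, our method does not decide whether a line of defects with $q<1$ can create an infinite cluster at $p=p_c(d)$. The answer is known to be negative for $d=2$ and for large $d$~\cite{zhang,nw}. We also do not treat the right-continuity of $q_c$ on $(0,p_c(d))$.
\end{rem}

\end{document}
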